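\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vt}{\,\overline{\otimes}\,}

\begin{document}
\title{A H\"ormander theorem for free stochastic differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\textbf{Abstract}
\end{center}

\begin{quotation}
We prove that the solution of a system of free stochastic differential equations with polynomial coefficients has bounded conjugate variables at every positive time, provided that a Lie bracket condition holds at the initial point. For scalar initial values the condition is also necessary. Either it holds, and the free Fisher information and both free entropies are finite at all positive times, or it fails, and all three are infinite at all times.\bigskip
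\end{quotation}

\section{Introduction}

A system of free stochastic differential equations (SDEs) has the form
\begin{equation}\label{sde}
dX_t^i=a_i(X_t)\,dt+\sum_{k=1}^m\sigma_{ik}(X_t)\#dW_t^k,\qquad i=1,\dots,d.
\end{equation}
The unknown $X_t$ is a $d$-tuple of self-adjoint operators, and $W^1,\dots,W^m$ are free Brownian motions, free from each other and from $X_0$. Each $\sigma_{ik}$ is a finite sum of tensors $p\otimes q$, and $(p\otimes q)\#dW$ stands for $p\,(dW)\,q$. In this paper the $a_i$, $p$ and $q$ are non-commutative polynomials. One may picture the $X^i_t$ as huge Hermitian matrices that interact through the coefficients. There may be fewer noises than unknowns, and the diffusion coefficients may vanish.

The calculus needed for (\ref{sde}) was built by Biane and Speicher \cite{BSa}. Kargin \cite{K} proved local existence and uniqueness for equations with general coefficients, and he derived an equation for the Cauchy transform of the solution. In several examples with $d=1$ this equation can be solved, and it shows that the solution has a bounded spectral density. Already for $dX=\theta X\,dt+X\,dW+(dW)X$ no solution was found in \cite{K}, and for systems there is in general no closed equation for a Cauchy transform. So the basic question remains: when does the solution of a free SDE have a regular distribution?

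For classical SDEs the answer is H\"ormander's theorem \cite{H}. If suitable Lie brackets of the coefficients span the space at the starting point, then the solution has a smooth density. Malliavin created his calculus \cite{M} in order to prove this probabilistically. A free Malliavin calculus has been available since \cite{BSa}, but as far as we know no free version of H\"ormander's theorem has been obtained. The goal of this paper is to prove one, together with its converse.

Non-commuting operators have no joint density. The regularity of their joint distribution is measured instead by Voiculescu's free Fisher information $\Phi^*$, and by his microstates and non-microstates free entropies $\chi$ and $\chi^*$. To formulate the bracket condition, we replace $dW^k$ by a formal non-commuting letter $h$. This gives vector fields $\Sigma_k^h=(\sigma_{ik}\#h)_i$. We take their iterated Lie brackets with each other and with the Stratonovich drift, using a new letter each time. At a scalar point $x_0\in\mathbb R^d$ each bracket becomes a polynomial in the letters with coefficients in $\C^d$. Condition (H) says that these coefficients span $\C^d$. A similar condition makes sense for arbitrary $X_0$.

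Theorem \ref{main} states that under (H) the tuple $X_t$ has bounded conjugate variables for all $t>0$, for as long as the solution exists. In particular $\Phi^*(X_t)<\infty$. Moreover, every non-zero real linear combination of the $X_t^i$ has a bounded density. No convexity, smallness or growth assumption is made. For scalar $X_0$, Theorem \ref{dichotomy} shows that at each fixed $t>0$
\[
\text{(H)}\iff\Phi^*(X_t)<\infty\iff\chi(X_t)>-\infty\iff\chi^*(X_t)>-\infty .
\]

For example, a single polynomial equation started at a scalar has only two possible behaviors. Its solution stays scalar, or it has a bounded density at all positive times. As a second example, consider the pair
\[
\Big(W_t,\ i\int_0^t\big(W_s\,dW_s-(dW_s)W_s\big)\Big),
\]
which is built from one free Brownian motion. Its classical analog has second coordinate zero. Its $N\times N$ analog has no density for any $N$, because the second coordinate is traceless. Nevertheless, the free pair satisfies (H).

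Let us compare the proof with the classical one. Following Malliavin and Bismut \cite{B}, we pull the vector fields back by the Jacobian of the flow and use the uniqueness of the semimartingale decomposition. The free Jacobian lives in a tensor product of von Neumann algebras, where the Burkholder--Gundy inequality of \cite{BSa} does not apply. We bound it by rough path arguments in the spirit of \cite{L,G,CD,DS}. In return, free quadratic variations converge in operator norm. The classical qualitative argument can therefore be run in every state, normal or not, and it shows that the Malliavin matrix has a \emph{bounded} inverse. For the converse we use an idea that has no commutative counterpart. The inner vector field $hx-xh$ is always tangent to the motion. If (H) fails, this forces a certain polynomial matrix in $X_t$ to have a kernel, and an extension of the method of Mai, Speicher, Weber and Yin \cite{MSW,MSY} then shows that the entropy is $-\infty$.

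The earlier regularity results closest to ours concern additive noise that acts on every coordinate. Voiculescu \cite{Vb} treated $X_0+W_t$. Biane and Speicher \cite{BSb} studied the density for one equation with a drift. Dabrowski \cite[Theorem 25]{Db} obtained bounded conjugate variables for systems with additive noise and polynomial drift, using a Malliavin-type derivation. In his work on time reversal \cite{Dc}, the existence of suitable conjugate variables is a hypothesis, which is verified for the free Brownian motion and the liberation process. Diez \cite{Di} developed Sobolev spaces for the free Malliavin calculus and related the gradient to dual systems. For global existence of solutions see Wei and Yin \cite{WY}. The entropies $\chi$ and $\chi^*$ differ in general (see \cite{J}), and the finiteness of $\chi$ requires its own argument.

Section \ref{prelim} contains the preliminaries and the stochastic calculus in tensor products. The main theorems are stated in Section \ref{statements} and proved in Sections \ref{jacobian}--\ref{necessity}. Section \ref{examples} gives examples.

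\section{Free Stochastic Integration and Free Entropy}\label{prelim}

\subsection{The free Brownian motion and the gradient}

All von Neumann algebras carry a faithful normal tracial state, which is always denoted $\tau$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_p$ for the $L^p$-norm. Fix $T>0$, and let $W'$ be a copy of $W=(W^1,\dots,W^m)$ that is free from $(X_0,W)$. Let $\A$ be generated by $X_0$ and $W$, and let $\widetilde\A$ be generated by $\A$ and $W'$. A subscript $t$ indicates the subalgebra generated up to time $t$. Put $\N=\A\vt\A^{op}$.

With $H=L^2([0,T];\C^m)$ we have the Fock space decomposition
\[
L^2(\A)=\bigoplus_{n\ge0}F_n,\qquad F_n=L^2(\A_0)\otimes\big(H\otimes L^2(\A_0)\big)^{\otimes n}.
\]
For real $f\in H$, the operator $W(f)=\sum_k\int f_k\,dW^k$ acts as $l(f)+l(f)^*$, where $l(f)\eta=1\otimes f\otimes\eta$. If $y\in\A_s$ and $f,g$ vanish on $[0,s]$, then
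\begin{equation}\label{fock}
l(f)^*\,y\,l(g)=\tau(y)\langle g,f\rangle .
\end{equation}
The same description applies to $\widetilde\A$ and to the opposite algebras.

Let $\rho_\theta$ be the automorphism of $\widetilde\A$ that fixes $X_0$ and rotates $(W,W')$, so that $\rho_\theta W=\cos\theta\,W+\sin\theta\,W'$. The map $\iota(y\otimes f\otimes z)=yW'(f)z$ is an isometry of $\A$-bimodules from $L^2(\A)\otimes H\otimes L^2(\A)$ into $L^2(\widetilde\A)$. If $y\in\A$ and $\theta\mapsto\rho_\theta y$ is differentiable in norm at $0$, then the derivative has the form $\iota(\nabla y)$. This defines the free Malliavin gradient of \cite{BSa}. On a word in the Fock space, $\nabla$ is the sum of all cuts of the word at a letter from $H$. We regard $\nabla y$ as a function $s\mapsto\nabla_sy$ whose values are rows of $m$ elements of $L^2(\N)$.

Let $\Pi_n$ be the projection onto $F_n$ in the second factor of $L^2(\N)$. A word has at most one cut that leaves $n$ letters on the right, so
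\begin{equation}\label{cut}
\|\Pi_n\nabla y\|_2\le\|y\|_2 .
\end{equation}
The compression of $\rho_\theta$ to $L^2(\A)$ acts on $F_n$ as $\cos^n\theta$. Hence, if $w\in L^2(\N)$ and $w(\theta)=(\id\otimes\rho_\theta)w$ is of class $C^2$, then
\begin{equation}\label{number}
\sum_n n^2\|\Pi_nw\|_2^2\le\|w''(0)\|_2^2 .
\end{equation}
The same holds in the first factor.

\subsection{Stochastic integrals in tensor products}

For continuous adapted $U,V$ in $\widetilde\A$, the free Burkholder--Gundy inequality \cite[Theorem 3.2.1]{BSa} states that
\begin{equation}\label{BG}
\Big\|\int U\,dW^k\,V\Big\|^2\le8\int\|U\|^2\|V\|^2dt .
\end{equation}
We need a substitute in tensor products. Let $\B$ be a matrix algebra over a von Neumann tensor product of finitely many copies of $\widetilde\A$ and $\widetilde\A^{op}$, which we call \emph{legs}. Give $\B$ the product filtration. Let $B^\alpha$ run over the components of $W$ and $W'$, each placed in one of the legs, and put $B^\alpha_{st}=B^\alpha_t-B^\alpha_s$. Let $\tau_\alpha:\B\to\B$ take the trace in the leg of $B^\alpha$.

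Suppose that $U$ and $V$ are adapted, $U$ is norm continuous and $V$ is $L^2$-continuous. The terms of a left Riemann sum for $\int U\,dB^\alpha V$ are orthogonal. So the integral exists in $L^2$, and
\begin{equation}\label{L2}
\Big\|\int U\,dB^\alpha V\Big\|_2^2\le\int\|U\|^2\|V\|_2^2\,dt .
\end{equation}

\begin{lemma}\label{double}
Let $Y\in\B_s$, and let $\Delta_i^\alpha$ be the increments of $B^\alpha$ over disjoint intervals $I_i\subset[s,T]$. Then for all scalars $c_{ij}$,
\[
\Big\|\sum_{i,j}c_{ij}\big(\Delta_i^\alpha Y\Delta_j^\beta-\delta_{ij}\delta_{\alpha\beta}|I_i|\tau_\alpha(Y)\big)\Big\|\le4\|Y\|\Big(\sum_{i,j}|c_{ij}|^2|I_i||I_j|\Big)^{1/2}.
\]
\end{lemma}

\textbf{Proof:} Represent each leg on its Fock space, and write $\Delta_i^\alpha=l_i+l_i^*$ and $\Delta_j^\beta=m_j+m_j^*$. For any operators $T_i$, the sum $Z=\sum l_iT_i$ satisfies $\|Z\|^2\le\sum|I_i|\|T_i\|^2$, as we see by computing $Z^*Z$. Take $T_i=Y\sum_jc_{ij}\Delta_j^\beta$, so that $\|T_i\|^2\le4\|Y\|^2\sum_j|c_{ij}|^2|I_j|$.

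If $\alpha$ and $\beta$ belong to different legs, then $Z=\sum l_i^*T_i$ obeys the same bound. Indeed, (\ref{fock}) removes the off-diagonal terms of $ZZ^*$. If they belong to the same leg, then by (\ref{fock}) the terms $l_i^*Ym_j$ cancel the subtracted ones. What remains is $\sum l_iT_i$ plus the adjoint of $\sum_jm_j(Y^*\sum_i\bar c_{ij}l_i)$, and the first bound applies to both. QED.

It follows that for $Y\in\B_s$,
\begin{equation}\label{area}
\Big\|\int_s^tB^\alpha_{sr}Y\,dB_r^\beta\Big\|\le4\|Y\|(t-s),
\end{equation}
and likewise in the reverse order. It also follows that for norm continuous adapted $U,Y,V$, as the mesh of a partition tends to zero,
\begin{equation}\label{qv}
\sum_iU_{t_i}\Delta_i^\alpha Y_{t_i}\Delta_i^\beta V_{t_i}\longrightarrow\delta_{\alpha\beta}\int U\tau_\alpha(Y)V\,dt\quad\text{in operator norm.}
\end{equation}
To see this, freeze $U,Y,V$ on the blocks of a coarser partition and apply the lemma with $c_{ij}=\delta_{ij}$ on each block.

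Call an adapted process $Z$ \emph{controlled} if
\[
Z_t-Z_s=\sum_\nu U_{\nu,s}B^{\alpha_\nu}_{st}V_{\nu,s}+O(t-s)
\]
in norm, where the sum is finite and $U_\nu,V_\nu$ are adapted and $1/2$-H\"older in norm (compare \cite{G,DS}). Controlled processes form an algebra. By (\ref{BG}), a norm continuous solution of (\ref{sde}) is controlled.

\begin{lemma}\label{integral}
If $U$ and $V$ are controlled, then the left Riemann sums of $\int U\,dB^\alpha V$ converge in norm, and $\int_s^tU\,dB^\alpha V=U_sB^\alpha_{st}V_s+O(t-s)$.
\end{lemma}

\textbf{Proof:} Let the leading parts of the increments of $U$ and $V$ be $\sum U^1B^\beta U^2$ and $\sum V^1B^\gamma V^2$. Put
\begin{align*}
G_{st}=U_sB^\alpha_{st}V_s&+\sum U_s^1\Big(\int_s^tB^\beta_{sr}U_s^2\,dB^\alpha_r\Big)V_s\\
&+\sum U_s\Big(\int_s^tdB^\alpha_r\,V^1_sB^\gamma_{sr}\Big)V_s^2 .
\end{align*}
Let $s<u<t$, and ignore terms that are $O((t-s)^{3/2})$, using (\ref{area}). The first term contributes $-(U_u-U_s)B^\alpha_{ut}V_s-U_sB^\alpha_{ut}(V_u-V_s)$ to $G_{st}-G_{su}-G_{ut}$. The other two contribute
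\[
\sum U^1_sB^\beta_{su}U^2_sB^\alpha_{ut}V_s+\sum U_sB^\alpha_{ut}V^1_sB^\gamma_{su}V^2_s .
\]
These contributions cancel. By the sewing lemma \cite{G,FP}, the sums of $G$ over partitions of $[s,t]$ converge in norm to a limit of the form $G_{st}+O((t-s)^{3/2})$.

The iterated integrals contribute nothing to this limit. Indeed, freezing their coefficients on blocks of length $\eta$ costs $O(\eta^{1/2})$ by (\ref{area}), and on each block their sum tends to zero with the mesh by Lemma \ref{double}. QED.

By an \emph{It\^o process} we mean a process with $dZ=\sum_\nu U_\nu\,dB^{\alpha_\nu}V_\nu+Y\,dt$, where $U_\nu,V_\nu$ are controlled and $Y$ is adapted and norm continuous. It\^o processes are controlled by Lemma \ref{integral}. By (\ref{qv}) they form an algebra, with $d(Z_1Z_2)=dZ_1Z_2+Z_1dZ_2+dZ_1dZ_2$ and
\begin{equation}\label{itorule}
dB^\alpha\,Y\,dB^\beta=\delta_{\alpha\beta}\,\tau_\alpha(Y)\,dt .
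\end{equation}

\begin{lemma}\label{linear}
Let $\Xi$ be an It\^o process. The equation $J_t=1+\int_0^td\Xi\,J$ has a unique adapted $L^2$-continuous solution. The solution is bounded and invertible, $J$ and $K=J^{-1}$ are It\^o processes, and $dK=K(-d\Xi+d\Xi\,d\Xi)$. The norms and H\"older constants of $J$ and $K$ are bounded in terms of $T$ and the constants that control the coefficients of $\Xi$.
\end{lemma}

\textbf{Proof:} Uniqueness follows from (\ref{L2}) and Gronwall's inequality. Put $\Xi^{(0)}=1$ and $\Xi^{(n)}_{st}=\int_s^td\Xi_r\,\Xi^{(n-1)}_{sr}$. By (\ref{L2}), $\|\Xi^{(n)}_{st}\|_2\le C^n(t-s)^{n/2}/\sqrt{n!}$. We claim that $\|\Xi^{(n)}_{st}\|\le c_n(t-s)^{n/2}$.

For $n=1$ this is Lemma \ref{integral}. For $n=2$ write $\Xi^{(2)}_{st}=\int_s^td\Xi\,\Xi-(\Xi_t-\Xi_s)\Xi_s$. The leading terms given by the same lemma cancel. For $n\ge3$ we argue as in Lyons' extension theorem \cite{L}. We have
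\[
\Xi^{(n)}_{st}=\Xi^{(n)}_{su}+\Xi^{(n)}_{ut}+\sum_{i=1}^{n-1}\Xi^{(n-i)}_{ut}\Xi^{(i)}_{su}.
\]
Bisect $[s,t]$ repeatedly. The sum of $\Xi^{(n)}$ over the dyadic intervals tends to zero in $L^2$, and $\sum_{k\ge0}2^k2^{-(k+1)n/2}\le2$. Hence we can take $c_n=2\sum_{i=1}^{n-1}c_ic_{n-i}$. This Catalan-type recursion gives $c_n\le C^n$.

Thus $J_{st}=\sum_n\Xi^{(n)}_{st}$ converges in norm for small $t-s$, and
\[
J_t=J_{st}J_s=\big(1+\Xi_t-\Xi_s+O(t-s)\big)J_s .
\]
So $J$ is bounded and invertible, and $J$ and $K$ are controlled. The formula for $dK$ follows by summing $\Delta K=-K\Delta J\,K+K\Delta J\,K\Delta J\,K+O((\Delta t)^{3/2})$ over partitions. QED.

The next lemma replaces the Doob--Meyer decomposition. The state in it need not be normal.

\begin{lemma}\label{doob}
Let $Z$ be a column of $d$ It\^o processes with $dZ=\sum_\nu U_\nu\,dB^{\alpha_\nu}q_\nu+Y\,dt$, where $q_\nu$ lies in the leg of $B^{\alpha_\nu}$. Let $\omega$ be a state on $M_d(\B)$, and put $\K_\omega=\{z\in\B^d:\omega(zz^*)=0\}$. Suppose that $t>0$ and that $Z_s\in\K_\omega$ for all $s\le t$. Then for all $s\le t$ we have $Y_s\in\K_\omega$, and for each $\alpha$ the tensor $\sum_{\alpha_\nu=\alpha}U_{\nu,s}\otimes q_{\nu,s}$ can be written with all first factors in $\K_\omega$.
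\end{lemma}

\textbf{Proof:} The set $\K_\omega$ is a norm closed right $\B$-module, so $\omega$ vanishes on the sums $\sum_i\Delta Z_i\,\Delta Z_i^*$. By (\ref{qv}) these sums converge in norm to
\[
\int_0^t\sum_{\alpha_\nu=\alpha_\mu}U_\nu\,\tau(q_\nu q_\mu^*)\,U_\mu^*\,ds .
\]
The integrand is positive and continuous, so $\omega$ vanishes on it for every $s$. At a fixed $s$, rewrite each tensor with orthonormal $q_\nu$. The integrand becomes $\sum U_\nu U_\nu^*$, which proves the second claim.

It follows that the Riemann sums of the stochastic integral lie in $\K_\omega$. They converge in norm by Lemma \ref{integral}. Hence $\int_0^sY\,dr\in\K_\omega$ for all $s\le t$, and so $Y_s\in\K_\omega$. QED.

\subsection{Fisher information and entropy}

Let $\Pol=\C\langle x_1,\dots,x_d\rangle$, and let $\partial_j:\Pol\to\Pol\otimes\Pol^{op}$ be the derivation with $\partial_jx_i=\delta_{ij}1\otimes1$. The \emph{conjugate variables} of a self-adjoint tuple $X$ are the elements $\xi_j\in L^2(W^*(X))$ with $\tau(\xi_jP(X))=\tau(\partial_jP(X))$ for all $P\in\Pol$. If they exist, then $\Phi^*(X)=\sum\|\xi_j\|_2^2$. Otherwise $\Phi^*(X)=\infty$.

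Let $S$ be a standard free semicircular tuple that is free from $X$. By \cite{Vb}, $\Phi^*(X+\sqrt\varepsilon S)\le\min(\Phi^*(X),d/\varepsilon)$. The non-microstates entropy \cite{Vb} and the entropy dimension \cite{CS} are
\begin{align*}
\chi^*(X)&=\frac12\int_0^\infty\Big(\frac d{1+\varepsilon}-\Phi^*(X+\sqrt\varepsilon S)\Big)d\varepsilon+\frac d2\log2\pi e,\\
\delta^\star(X)&=d-\liminf_{\varepsilon\to0}\varepsilon\,\Phi^*(X+\sqrt\varepsilon S).
\end{align*}
Let $\Gamma$ be the set of $d$-tuples of Hermitian $N\times N$ matrices of norm at most $R$ whose moments lie in a given neighborhood of those of $X$. Measure its volume with the inner product $N\,\mathrm{Tr}$. The microstates entropy $\chi(X)$ is obtained from $\limsup_NN^{-2}\log\mathrm{vol}\,\Gamma$ by taking the infimum over neighborhoods and then the supremum over $R$. It is upper semicontinuous under norm bounded convergence in distribution \cite{Va}, and $\chi\le\chi^*$ \cite{BCG}. Consequently,
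\begin{equation}\label{implications}
\delta^\star(X)<d\quad\Longrightarrow\quad\Phi^*(X)=\infty,\quad\chi(X)=\chi^*(X)=-\infty .
\end{equation}

Put $D_jP=(\id\otimes\tau)\partial_jP(X)$. If $\xi_j$ exists, put $D_j^\dagger P=P(X)\xi_j-D_jP$. The Leibniz rule gives
\begin{equation}\label{adjoint}
\langle D_jP,R(X)\rangle=\langle P(X),D_j^\dagger R\rangle,\qquad P,R\in\Pol .
\end{equation}
We will also use Dabrowski's identity and inequality (\cite[Lemma 12]{Da} and its proof; see also \cite[Section 8.2]{MS}):
\begin{equation}\label{dab}
\langle D_j^\dagger P,D_j^\dagger R\rangle=\langle D_j^\dagger(R^*P),\xi_j\rangle,\qquad\|D_j^\dagger P\|_2\le\|\xi_j\|_2\|P(X)\| .
\end{equation}

\section{Regularity of Free Stochastic Differential Equations}

\subsection{The bracket condition and the main theorems}\label{statements}

Let $a_i\in\Pol$ be self-adjoint, and let $\sigma_{ik}\in\Pol\otimes\Pol^{op}$ be invariant under $p\otimes q\mapsto q^*\otimes p^*$. Picard's method, as in \cite[Theorem 3.1]{K}, gives a unique self-adjoint solution of (\ref{sde}) up to the time at which its norm explodes. We fix any smaller time $T$. The moments $\tau(P(X_t))$ are real-analytic on $[0,T]$ (Lemma \ref{parameters} below).

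A \emph{field} is a $d$-tuple of non-commutative polynomials in $x_1,\dots,x_d$ and in additional \emph{letters} $g,h,h_1,h_2,\dots$. Its coefficients are complex-valued real-analytic functions of $t\in[0,T]$. Let $V'U$ be the derivative of $V$ with respect to $x$ in the direction $U$, and let $[U,V]=V'U-U'V$. For monomials that contain the letter $g$ exactly twice, define
\[
\langle p\,g\,q\,g\,r\rangle=\begin{cases}\tau(q(X_t))\,pr&\text{if $q$ contains no letter,}\\0&\text{otherwise,}\end{cases}
\]
and extend by linearity. The diffusion fields and the Stratonovich drift are
\[
\Sigma_k^h=(\sigma_{ik}\#h)_{i=1}^d,\qquad A=a-\frac12\sum_k\big\langle(\Sigma_k^g)'\Sigma_k^g\big\rangle .
\]
Let $\mathcal L$ be the smallest set of fields that contains all $\Sigma_k^h$ and is closed under the operations
\begin{equation}\label{operations}
V\mapsto\partial_tV+[A,V],\qquad V\mapsto[\Sigma_k^h,V],
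\end{equation}
where $h$ is a letter that does not occur in $V$.

Let $w=h_1\cdots h_n$ be a word in the letters, with $n\ge1$ and repetitions allowed. Collect the monomials $p_0h_1p_1\cdots h_np_n$ of $V$, where $p_j\in\Pol$, and replace each by $p_0\otimes\dots\otimes p_n$. This gives a column of tensors $V_w$. We evaluate it at time $t$ and at $X_t$, in the algebra $\B_n=\A^{\vt n}\vt\A^{op}$. The two outer legs of $\B_n$ form a copy of $\N$. A \emph{slice} of $V$ at time $t$ is a column in $\N^d$ obtained from some $V_w(X_t)$ by applying a linear functional to the inner legs. Our hypothesis is the following.

\medskip
\noindent\textbf{(H)} \emph{The slices at time $0$ of the fields in $\mathcal L$ generate $\N^d$ as a right $\N$-module.}
\medskip

The It\^o formula gives all derivatives of the moments at $t=0$, so (H) can be checked without solving the equation. If $X_0=x_0\in\mathbb R^d$, then at $t=0$ each $V_w(x_0)$ is a vector in $\C^d$. Let $E$ be the span of these vectors for $V\in\mathcal L$. In this case (H) means that $E=\C^d$.

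\begin{theorem}\label{main}
Suppose that (H) holds and let $t\in(0,T]$. Then the Malliavin matrix $\int_0^t\nabla_sX_t(\nabla_sX_t)^*ds$ is invertible in $M_d(\N)$, and there is a constant $c_t$ such that
\begin{equation}\label{dual}
\|(\id\otimes\tau)\partial_jP(X_t)\|_2\le c_t\|P(X_t)\|_2\qquad\text{for all }P\in\Pol\text{ and all }j.
\end{equation}
The tuple $X_t$ has conjugate variables, and they are bounded operators. Every non-zero real linear combination of the $X_t^i$ has a bounded spectral density.
\end{theorem}

\begin{theorem}\label{dichotomy}
Suppose that $X_0\in\mathbb R^d$.
\begin{enumerate}
\item[(i)] If (H) holds, then for every $t\in(0,T]$ we have $\Phi^*(X_t)<\infty$, $\chi^*(X_t)\ge\chi(X_t)>-\infty$ and $\delta^\star(X_t)=d$.
\item[(ii)] If (H) fails, then for every $t\in[0,T]$ we have $\Phi^*(X_t)=\infty$, $\chi^*(X_t)=\chi(X_t)=-\infty$ and $\delta^\star(X_t)<d$.
\end{enumerate}
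\end{theorem}

Some restriction on $X_0$ is needed in (ii), as the case of semicircular $X_0$ and $a=\sigma=0$ shows. The following properties hold for every tuple with $\Phi^*<\infty$, by \cite[Theorem 1.1]{BM} and \cite{Da}.

\begin{corollary}
Suppose that (H) holds and $t\in(0,T]$. Then every non-constant self-adjoint polynomial in $X_t$ has a H\"older continuous distribution function. If $d\ge2$, then $W^*(X_t)$ is a $\mathrm{II}_1$ factor without property $\Gamma$.
\end{corollary}

\subsection{The Jacobian}\label{jacobian}

Identify a tensor $p\otimes q$ with the monomial $phq$. The linearization of (\ref{sde}) defines an It\^o process $\Xi$ in $M_d(\N)$ by the rule
\[
d\Xi\cdot Z=a'Z\,dt+\sum_k(\Sigma^g_k)'Z\,\big|_{g=dW^k}\qquad\text{at }x=X_t .
\]
Here and below, $dW^k$ is placed in the leg in which $g$ stands. Let $J$ and $K=J^{-1}$ be given by Lemma \ref{linear}. For a field $V$ in which every monomial contains a letter, let $\Lambda_t(V)$ be the family of the columns $K_tV_w(X_t)\in\B_n^d$, indexed by the words $w$.

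\begin{lemma}\label{parameters}
(i) Let $Z$ be $J$, $K$ or $p(X)\otimes q(X)$, where $p,q\in\Pol$. Then $(\id\otimes\rho_\theta)Z$ and $(\rho_\theta\otimes\id)Z$ are real-analytic in $\theta$ near $0$, as norm continuous processes on $[0,T]$.

(ii) The moments of $X_t$ are real-analytic on $[0,T]$. For each $V$ there is a map $\zeta\mapsto\Lambda^\zeta$, real-analytic in norm on $[-1,1]$, such that the entries of $\Lambda^\zeta$ have the same joint $*$-distribution as those of $\Lambda_{\zeta^2T}(V)$.
\end{lemma}

\textbf{Proof:} For $z\in\C^3$, replace $dt$ by $z_0\,dt$ and $dW$ by $z_1dW+z_2dW'$ in (\ref{sde}). Consider the integral equation on the Banach space of norm continuous adapted $d$-tuples in $\widetilde\A$. By (\ref{BG}), its right side is a continuous polynomial map of $(z,X)$. The derivative $\mathcal V$ of this map in $X$ satisfies $\|(\mathcal VY)_t\|^2\le C\int_0^t\|Y_s\|^2ds$, so $1-\mathcal V$ is invertible. By the implicit function theorem, if the solution exists for some $z$, then it exists for all nearby $z$ and is holomorphic in $z$. It is controlled with locally uniform constants.

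Now build $\Xi$ with the parameter $z$ in the first leg and a parameter $\tilde z$ in the second, where $\tilde z_0=z_0$. The corresponding $J$ is holomorphic with values in $L^2$, because its Picard iterates are. By Lemma \ref{linear}, $J$ and $K$ are locally uniformly bounded and H\"older in norm. By Cauchy's formula, they are holomorphic as norm continuous processes.

For (i), take $(1,1,0)$ in one leg and $(1,\cos\theta,\sin\theta)$ in the other. For (ii), take $z=\tilde z=(\zeta^2,\zeta,0)$. By Brownian scaling the solution exists for all $\zeta\in[-1,1]$. The resulting pair $(X,K)$ at time $T$ is the image of $(X_{\zeta^2T},K_{\zeta^2T})$ under a trace preserving embedding, applied in each leg. The moments are thus even analytic functions of $\zeta$, and hence analytic functions of $t=\zeta^2T$. QED.

\begin{proposition}\label{formulas}
Let $R_s=K_s\sigma(X_s)$, a $d\times m$ matrix over $\N$. Then $\nabla_sX_t=J_tR_s1_{s\le t}$. Moreover, if $g$ does not occur in $V$, then
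\begin{equation}\label{ito}
\begin{split}
d\Lambda(V)={}&\sum_k\Lambda([\Sigma_k^g,V])\big|_{g=dW^k}\\
&+\Lambda\Big(\partial_tV+[A,V]+\frac12\sum_k\big\langle[\Sigma_k^g,[\Sigma_k^g,V]]\big\rangle\Big)dt .
\end{split}
\end{equation}
\end{proposition}

\textbf{Proof:} Differentiate the equation for $\rho_\theta X$ at $\theta=0$. The derivative $\iota(\nabla X_t)$ solves the linearized equation with the source term $\sum_k\int\sigma_{ik}(X)\#dW'^k$. Apply the bimodule isometry $\iota^{-1}$ to the Riemann sums, and pair the result with a continuous $f\in H$. We find that the adapted $L^2$-continuous process $Y_t=\int\nabla_sX_t\,f(s)\,ds$ satisfies
\[
Y_t=\int_0^t\sigma(X_s)f(s)\,ds+\int_0^td\Xi\,Y .
\]
The process $J_t\int_0^tR_sf(s)\,ds$ satisfies the same equation. By (\ref{L2}) and Gronwall's inequality the two are equal, which proves the first claim.

Rule (\ref{itorule}) says that two copies of $dW^k$ are contracted by $\langle\cdot\rangle$. We omit the sums over $k$ and write $\Sigma=\Sigma^g_k$. Then
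\[
dV=V'\Sigma\,\big|_{g=dW}+\big(\partial_tV+V'a+\tfrac12\langle V''(\Sigma,\Sigma)\rangle\big)dt .
\]
By Lemma \ref{linear}, $d(KV)=K(dV-d\Xi\,V+d\Xi\,d\Xi\,V-d\Xi\,dV)$. The martingale part is the one in (\ref{ito}), and the drift is $K$ times
\[
\partial_tV+[a,V]+\big\langle\tfrac12V''(\Sigma,\Sigma)-\Sigma'(V'\Sigma)+\Sigma'(\Sigma'V)\big\rangle .
\]
The expression inside $\langle\cdot\rangle$ equals $\frac12[\Sigma,[\Sigma,V]]-\frac12[\Sigma'\Sigma,V]$. Finally, $\langle[\Sigma'\Sigma,V]\rangle=[\langle\Sigma'\Sigma\rangle,V]$. Indeed, every monomial of $V$ contains a letter, so the terms in which $V$ is inserted between the two $g$'s contract to zero. QED.

\subsection{Sufficiency of the bracket condition}

Fix $t\in(0,T]$ and a state $\varphi$ on $M_d(\N)$. Call a field $V$ \emph{null} if every monomial of $V$ contains a letter and $K_sv\in\K_\varphi$ for every slice $v$ of $V$ at every time $s\le t$. Let $\omega=\varphi\otimes\tau$ on $M_d(\B_n)$, where $\tau$ acts on the inner legs. Expanding the inner legs in an orthonormal family, we see that $V$ is null if and only if $K_sV_w(X_s)\in\K_\omega$ for all $w$ and all $s\le t$.

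\begin{lemma}\label{null}
The null fields form a vector space that is closed under the following operations:
\begin{enumerate}
\item[(a)] replacing letters by polynomials in the letters without constant term;
\item[(b)] the contraction $\langle\cdot\rangle$, if each monomial contains a letter other than $g$;
\item[(c)] the operations (\ref{operations}).
\end{enumerate}
\end{lemma}

\textbf{Proof:} Operation (a) only inserts inner legs equal to $1$ and relabels the words, so it does not enlarge the span of the slices.

For (b), write a component of a null field at time $s$ as $\sum v_\nu\otimes y_\nu$, with slices $v_\nu$ and elementary inner tensors $y_\nu$. The contraction takes the trace of one inner leg and multiplies its two neighbors, of which at most one is an outer leg. So it turns $v_\nu\otimes y_\nu$ into $v_\nu$ multiplied on the right by an element of some $\B_n$. This is also true at the last leg, because that leg carries the opposite product. Since $\K_\omega$ is a right module, the result is null.

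For (c), apply Lemma \ref{doob} to $KV_w(X)$ and formula (\ref{ito}). A leg $p\,g\,q$ other than the last one gives $p\,dB\,q$. A last leg $q\,g\,p$ also gives $p\,dB\,q$, in the opposite algebra. In both cases $q$ is an inner leg of $[\Sigma^g_k,V]$, and $K$ multiplies only the part to the left of $dB$. So the lemma applies, and the tensors in it are exactly the components of $\Lambda([\Sigma^g_k,V])$. Hence $[\Sigma^g_k,V]$ is null. Repeating this step and using (a) and (b), we see that $\langle[\Sigma_k^g,[\Sigma_k^g,V]]\rangle$ is null. The whole drift in (\ref{ito}) is null by Lemma \ref{doob}, so $\partial_tV+[A,V]$ is null too. QED.

\medskip
\textbf{Proof of Theorem \ref{main}:} The Malliavin matrix equals $J_tC_tJ_t^*$, where $C_t=\int_0^tR_sR_s^*\,ds$. Suppose that $C_t$ is not invertible. Then $\varphi(C_t)=0$ for some state $\varphi$ on $M_d(\N)$. By norm continuity, $\varphi(R_sR_s^*)=0$ for all $s\le t$, so the fields $\Sigma_k^h$ are null. By Lemma \ref{null}, all fields in $\mathcal L$ are null. Since $K_0=1$, condition (H) gives $\K_\varphi=\N^d$. This contradicts $\varphi(1)=1$.

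Now put $u_s=R_s^*C_t^{-1}K_t\,1_{s\le t}$. Then
\begin{equation}\label{inverse}
\int\nabla_sX_t\,u_s\,ds=1\quad\text{in }M_d(\N).
\end{equation}
By Lemma \ref{parameters}, $u_s$ is smooth in norm under $\rho_\theta$ in either leg, uniformly in $s$. Let $u^j$ be the $j$-th column of $u$. The chain rule $\nabla P(X_t)=\sum_i\partial_iP(X_t)\nabla X_t^i$ and (\ref{inverse}) give $\partial_jP(X_t)=\int\nabla_sP(X_t)\,u^j_s\,ds$. Therefore, for $y\in\A$,
\[
\langle D_jP,y\rangle=\langle\nabla P(X_t),w\rangle,\qquad w_s=(y\otimes1)(u_s^j)^* .
\]
The rotation $\id\otimes\rho_\theta$ does not affect $y\otimes1$, and the derivatives of $u$ are bounded in norm. So (\ref{number}) gives $\sum_n(1+n^2)\|\Pi_nw\|_2^2\le C\|y\|_2^2$. By (\ref{cut}) and the Cauchy--Schwarz inequality,
\[
|\langle D_jP,y\rangle|\le\|P(X_t)\|_2\sum_n\|\Pi_nw\|_2\le c_t\|P(X_t)\|_2\|y\|_2 .
\]
This proves (\ref{dual}).

Thus $D_j$ defines a bounded operator on $L^2(W^*(X_t))$, and the functional $P(X_t)\mapsto\tau(D_jP)=\tau(\partial_jP(X_t))$ is $L^2$-bounded. So $\xi_j$ exists. By (\ref{adjoint}), $P(X_t)\xi_j=(D_j+D_j^*)P(X_t)$. Hence $\xi_j$ is bounded, with $\|\xi_j\|\le2c_t$.

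Finally, $[D_j,X_t^i]=\delta_{ij}P_1$, where $P_1$ is the projection onto the scalars. Let $b$ be a real unit vector, $Y=\sum b_iX_t^i$ and $D=\sum b_jD_j$. Let $p$ be the spectral projection of $Y$ for an interval $I$ with center $\lambda$. Then
\[
\tau(p)^2=\langle[D,Y-\lambda]p,p\rangle\le\|D\|\,|I|\,\tau(p).
\]
So $Y$ has a density bounded by $\|D\|$. QED.

\subsection{The microstates entropy}

We transfer (\ref{inverse}) to random matrices. The last step, from classical entropy to microstates, is standard (see \cite[Appendix B]{ST}).

\medskip
\textbf{Proof of Theorem \ref{dichotomy}(i):} By Theorem \ref{main} and the inequality $\chi\le\chi^*$, it remains to show that $\chi(X_t)>-\infty$. Choose a real orthonormal basis $f_l$ of $H$. The semicircular variables $S_l=W(f_l)$ generate $\A$. For a polynomial $F$ in these variables, the coordinates of $\nabla F$ in the basis $f_l$ are the difference quotients $\partial_lF$. Let
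\[
|u|_1^2=\sum_{n,n'}(1+n+n')\|u^{n,n'}\|_2^2,
\]
where $u^{n,n'}$ is the component in $F_n\otimes F_{n'}$. This is finite by (\ref{number}). Below, $C$ denotes constants that do not depend on $\varepsilon$ or $N$.

Let $\varepsilon\in(0,1)$. There is a tuple $F$ of self-adjoint polynomials in finitely many $S_l$ such that $\|F_i\|\le\|X_t^i\|$ and $\|F-X_t\|_2+\|\nabla F-\nabla X_t\|_2\le\varepsilon$. To obtain it, approximate $X_t$ by Kaplansky's theorem and apply the compression of $\rho_\theta$, with a small $\theta$ chosen beforehand. This compression is a norm contraction, preserves polynomials, and is bounded from $L^2$ to the domain of $\nabla$.

Since $u$ is bounded, (\ref{inverse}) gives $\|1-\int\nabla F\,u\|_2\le C\varepsilon$. Keep finitely many terms of the expansion of $u$ in the basis $f_l$ and in the Fock basis. This gives polynomial tensors $v_{lj}$ such that
\[
|v|_1\le|u|_1,\qquad\|r\|_2\le C\varepsilon,\qquad\text{where }r_{ij}=\delta_{ij}-\sum_l\partial_lF_i\,v_{lj}.
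\]

Let $G_l$ and $G'_i$ be independent GUE matrices, that is, standard Gaussian vectors for the inner product $N\,\mathrm{Tr}$ on Hermitian matrices. Put $Y^N=F(G)+\varepsilon G'$. For a Hermitian matrix $M$ and an index $j$, consider the vector field on the space of $(G,G')$ whose components are the Hermitian parts of
\[
v_{lj}(G)\#M\quad\text{and}\quad\varepsilon^{-1}r_{ij}(G)\#M .
\]
The derivative of $Y_i^N$ along this field is exactly $\delta_{ij}M$. Hence the score of $Y^N$ in this direction is the conditional expectation of the Gaussian divergence of the field.

The Gaussian divergence of a field $b$ has second moment at most $\mathbb E|b|^2+\mathbb E\|Db\|_{HS}^2$. We use this for the $G$-components. The $G'$-components do not depend on $G'$, so they add only their mean square length. Now sum over $j$ and over $M$ in an orthonormal basis, and use $\sum_MMyM=N^{-1}\mathrm{Tr}(y)$. By Voiculescu's asymptotic freeness theorem, the classical Fisher information satisfies
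\[
I(Y^N)\le N^2\big(2|v|_1^2+\varepsilon^{-2}\|r\|_2^2+o(1)\big)\le CN^2
\]
for large $N$. Here squared norms are summed over the entries. Let $n=dN^2$. Stam's inequality $h\ge\frac n2\log(2\pi en/I)$ for the differential entropy gives $h(Y^N)\ge-CN^2$.

The matrices $Y^N$ converge in distribution, in probability, to $Y=F+\varepsilon S'$, where $S'$ is a semicircular tuple free from $\A$. If $\Gamma$ is a microstate set for $Y$ with $R$ large, then $p=\mathbb P(Y^N\notin\Gamma)\to0$. Conditioning on this event gives
\[
h(Y^N)\le\log2+(1-p)\log\mathrm{vol}\,\Gamma+\frac{pn}2\log\frac{2\pi e\,\mathbb E|Y^N|^2}{pn}.
\]
The last term is at most $o(N^2)$, so $\chi(Y)\ge-C$. Let $\varepsilon\to0$ and use the upper semicontinuity of $\chi$. QED.

\subsection{Necessity of the bracket condition}\label{necessity}

We need the following lemma. It adapts the kernel argument of \cite{MSW,MSY} to coefficients in an arbitrary tracial von Neumann algebra.

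\begin{lemma}\label{kernel}
Let $X$ be a self-adjoint $d$-tuple with $\delta^\star(X)=d$. Let $Q$ be a tracial von Neumann algebra, and let $B$ belong to the algebraic tensor product $\Pol\otimes Q$. If $B(x)\in Q$ is injective for some $x\in\C^d$, then $B(X)\in W^*(X)\vt Q$ is injective.
\end{lemma}

\textbf{Proof:} Replacing $B=B'+fg$ by $\left(\begin{smallmatrix}B'&f\\-g&1\end{smallmatrix}\right)$ does not affect injectivity at any point. After enlarging $Q$, we may therefore assume that $B(X)=B_0+\sum_j(X^j-x_j)\otimes B_j$, with $B_0\in Q$ injective.

Suppose that the kernel projection $p$ of $B(X)$ is not zero. Let $E_Q=\tau\otimes\id$, and let $e$ be the support of $E_Q(p)$, so that $p\le1\otimes e$. Write $B_0e=v|B_0e|$, where $v^*v=e$. Replace $Q$ by $eQe$ and $B$ by $v^*Be$. We still have $B(X)p=0$, and now both $B_0$ and $E_Q(p)$ have dense range. The algebra is finite, so there is a projection $q\ne0$ with $qB(X)=0$. We claim that
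\begin{equation}\label{claim}
E_Q(q)B_jE_Q(p)=0,\qquad j=1,\dots,d.
\end{equation}
This implies $E_Q(q)B_j=0$, hence $E_Q(B_j^*qB_j)=0$ and $qB_j=0$. Then $qB_0=0$, which is impossible.

To prove (\ref{claim}), let $X^\varepsilon=X+\sqrt\varepsilon S$ and $B^\varepsilon=B(X^\varepsilon)$. Let $\xi_j$, $D_j$ and $D_j^\dagger$ refer to $X^\varepsilon$, and let the last two act on the first factor of $\Pol\otimes Q$. For $y\in\Pol\otimes Q$, formulas (\ref{dab}) give
\[
\|D_j^\dagger y\|_2^2=\big\langle D_j^\dagger\big((\id\otimes\tau)(y^*y)\big),\xi_j\big\rangle\le\|\xi_j\|_2^2\|y\|^2,
\]
and therefore $\|D_jy\|_2\le2\|\xi_j\|_2\|y\|$. Since $D_j(By)-B^\varepsilon D_jy=B_jE_Q(y)$, formula (\ref{adjoint}) yields
\begin{align*}
|\tau(E_Q(z)^*B_jE_Q(y))|&=|\langle B^\varepsilon y,D_j^\dagger z\rangle-\langle D_jy,(B^\varepsilon)^*z\rangle|\\
&\le2\|\xi_j\|_2\big(\|B^\varepsilon y\|_2\|z\|+\|y\|\,\|(B^\varepsilon)^*z\|_2\big).
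\end{align*}
By Kaplansky's theorem, the bound extends to all $y,z\in W^*(X^\varepsilon)\vt Q$. Let $c\in Q$, and take for $y$ and $z$ the conditional expectations of $pc$ and $q$ onto this algebra. Then $\|B^\varepsilon y\|_2$ and $\|(B^\varepsilon)^*z\|_2$ are $O(\sqrt\varepsilon)$, so
\[
|\tau(E_Q(q)B_jE_Q(p)c)|\le C\big(\varepsilon\Phi^*(X^\varepsilon)\big)^{1/2}.
\]
The right side tends to zero along a sequence, because $\delta^\star(X)=d$. QED.

\medskip
\textbf{Proof of Theorem \ref{dichotomy}(ii):} Let $r=\dim E<d$, and let $\pi$ be the orthogonal projection of $\C^d$ onto $E^\perp$. We use null fields on $[0,T]$ for the state $\varphi=\tau(\pi\,\cdot\,\pi)/\tau(\pi)$. Thus $V$ is null exactly when $\pi\Lambda_t(V)=0$ for all $t$.

\emph{Step 1: every $V\in\mathcal L$ is null.} We show by induction on $n$ that $\|\pi\Lambda_t(V)\|_2=O(t^{n/2})$ as $t\to0$, for all $V\in\mathcal L$. The case $n=0$ is clear. Assume the claim for $n$, and apply $\pi$ to (\ref{ito}). We have $\pi\Lambda_0(V)=0$ by the definition of $E$. By the It\^o isometry, the martingale part has squared $L^2$-norm
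\[
\sum_k\int_0^t\|\pi\Lambda_s([\Sigma_k^g,V])\|_2^2\,ds=O(t^{n+1}).
\]
The drift is $O(s^{n/2})$ in $L^1$. This needs an explanation only for the contraction, which takes a trace and then multiplies an inner leg into its neighbor. That inner leg lies in a space of bounded dimension. Expanding it in an orthonormal basis $q_\nu$, we get
\[
\Big\|\sum z_\nu q_\nu\Big\|_1\le\sum\|z_\nu\|_2\le C\Big\|\sum z_\nu\otimes q_\nu\Big\|_2 .
\]
Hence $\|\pi\Lambda_t(V)\|_1=O(t^{(n+1)/2})$. So the Taylor coefficients at $0$ of the analytic function $\pi\Lambda^\zeta$ of Lemma \ref{parameters} vanish up to order $n$. The same bound therefore holds in $L^2$, which completes the induction. Thus all Taylor coefficients vanish, and $\pi\Lambda^\zeta=0$ on $[-1,1]$.

\emph{Step 2: the inner field $I=(hx_i-x_ih)_i$ is null.} By the Leibniz rule, $[A,I]=0$ and $[\Sigma_k^g,I]=\Sigma_k^{hg-gh}$. By Step 1 and Lemma \ref{null}, $\pi$ annihilates every term of (\ref{ito}) for $V=I$. Also $\Lambda_0(I)=0$, because $X_0$ is scalar.

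\emph{Step 3: a matrix of rank $r+1$.} Let $\mathcal M$ be the set of null fields that are linear in $h$ and contain no other letter. We view them as columns over $\Pol\otimes\Pol^{op}$. For $x,y\in\C^d$, let $V(t;x,y)\in\C^d$ be obtained by evaluating the first leg at $x$ and the second at $y$. In the ring of polynomials in $(x,y)$ with coefficients analytic in $t$, let $\mathcal I$ be the ideal generated by the minors of order $r+1$ of all matrices with columns in $\mathcal M$.

This ideal is not zero. Indeed, if $V\in\mathcal L$, then applying $p\mapsto\tau(p(X_t))$ to all inner legs of $V_w$ gives a field in $\mathcal M$. Its value at $(0;x_0,x_0)$ is $V_w(x_0)$. Choose $r$ such fields whose values form a basis of $E$, and choose $e\notin E$. We have $I(0;x_0,x_0+\eta e)=\eta e$. So for small $\eta\ne0$, these $r$ fields and $I$ are linearly independent at $(0;x_0,x_0+\eta e)$.

Next, let $L=\partial_t+A(x)\cdot\partial_x+A(y)\cdot\partial_y$. For $V\in\mathcal M$,
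\[
LV=\big(\partial_tV+[A,V]\big)+\big(\partial_jA_i(x,y)\big)_{i,j}\,V .
\]
The first term belongs to $\mathcal M$ by Lemma \ref{null}. The second is a fixed matrix applied to $V$, and the induced action on $(r+1)$-vectors takes minors to combinations of minors. Hence $L\mathcal I\subset\mathcal I$.

Suppose that at some time $t$ all elements of $\mathcal I$ vanish identically in $(x,y)$. Since $L\mathcal I\subset\mathcal I$, induction shows that all their time derivatives vanish at $t$. By analyticity $\mathcal I=0$, a contradiction. So for every $t\in[0,T]$ there are $r+1$ fields in $\mathcal M$ whose matrix at time $t$ has a square submatrix $B$ of order $r+1$ that is invertible at some scalar point $(x,y)$.

\emph{Step 4: conclusion.} The columns of that matrix are null fields, so at $X_t$ they lie in $J_t(E\otimes\N)$. Hence $B(X_t,X_t)$ is the product of an $(r+1)\times r$ and an $r\times(r+1)$ matrix over the finite algebra $\N$. It is therefore not injective.

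Suppose that $\delta^\star(X_t)=d$. The same then holds for $X_t$ as a tuple in $\A^{op}$. Lemma \ref{kernel} with $Q=M_{r+1}(\C)$ shows that $B(x,X_t)$ is injective. A second application, with $Q=M_{r+1}(\A^{op})$, shows that $B(X_t,X_t)$ is injective. This contradiction proves that $\delta^\star(X_t)<d$, and (\ref{implications}) gives the other claims. QED.

\subsection{Examples}\label{examples}

If we set all letters equal to $1$ and let the $x_i$ commute, our brackets become the ordinary Lie brackets. So (H) holds at a scalar point whenever the classical diffusion fields and their brackets span the space there. For additive noise we have $A=a$, and then brackets with the drift may be used as well.

\subsubsection{A single equation}

For $d=1$, each $\sigma_k$ is a polynomial $\sigma_k(x,y)$ in two commuting variables.

\begin{proposition}
Let $d=1$. If $\sum_k|\sigma_k(x,y)|^2>0$ for all $x,y$ in the spectrum of $X_0$, then $X_t$ has a bounded density for every $t\in(0,T]$. If $X_0$ is a scalar and the coefficients are arbitrary, then either $X_t$ is a scalar for all $t$, or it has a bounded density for every $t\in(0,T]$.
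\end{proposition}

\textbf{Proof:} In the first case $\sum_k\sigma_k(X_0)\sigma_k(X_0)^*$ is invertible, so (H) holds. In the second case, if (H) fails, then $E=0$. Step 2 above then gives $1\otimes X_t=X_t\otimes1$, so $X_t$ is a scalar. QED.

This applies to the equation $dX=\theta X\,dt+X\,dW+(dW)X$, $X_0=1$, from \cite{K}. Its solution exists for all time by (\ref{BG}) and Gronwall's inequality, and it has a bounded density for every $t>0$.

\subsubsection{Chains with one noise}

Consider the system
\[
dX^1=f_1(X)\,dt+dW,\qquad dX^{i}=\big(X^{i-1}+f_{i}(X^{i},\dots,X^d)\big)dt\quad(2\le i\le d),
\]
where the $f_i$ are self-adjoint polynomials. The case $d=2$, $f_2=0$ contains the free kinetic Langevin equation. Put $V_1=\Sigma^h$ and $V_{i+1}=[a,V_i]$. By induction, the $i$-th component of $V_i$ is $\pm h$ and the later components vanish. The slices form an invertible triangular matrix, so (H) holds for every initial value.

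\subsubsection{The area of one free Brownian motion}

Let $X_0=0$, $dX^1=dW$ and $dX^2=i(X^1dW-(dW)X^1)$. Then
\[
\Sigma^h=\big(h,\ i(x_1h-hx_1)\big),\qquad[\Sigma^g,\Sigma^h]=\big(0,\ 2i(gh-hg)\big).
\]
So $E=\C^2$, although the classical bracket vanishes. For each $t>0$ the pair $X_t$ has bounded conjugate variables and finite microstates entropy.

\subsubsection{Two solutions of the same equation}

Let $X^1$ and $X^2$ solve one equation, with the same noise and with different scalar initial values $x_1,x_2$.

For $dX=f(X)\,dt+dW$, the fields $\Sigma^h$ and $[a,\Sigma^h]$ give the vectors $(1,1)$ and $-(f'(x_1),f'(x_2))$. So (H) holds whenever $f'(x_1)\ne f'(x_2)$, and then the two solutions generate a $\mathrm{II}_1$ factor at every positive time.

For the explosive equation $dX=X(dW)X$ of \cite{K}, we have $\Sigma^h=(x_ihx_i)_i$ and $A=(-\tau(X^i_t)x_i^2)_i$. All brackets vanish, so $\dim E\le1$, and the pair has entropy $-\infty$ at all times. For $x_1x_2\neq0$ the reason can be seen directly. The It\^o formula gives $d(X^{-1})=-dW+\tau(X)\,dt$, so $(X^1_t)^{-1}-(X_t^2)^{-1}$ is a scalar.

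\begin{thebibliography}{MSW}

\bibitem[BM]{BM} M.~Banna and T.~Mai. H\"older continuity of cumulative distribution functions for noncommutative polynomials under finite free Fisher information. \emph{Journal of Functional Analysis}, 279:108710, 2020.

\bibitem[BCG]{BCG} P.~Biane, M.~Capitaine, and A.~Guionnet. Large deviation bounds for matrix Brownian motion. \emph{Inventiones Mathematicae}, 152:433--459, 2003.

\bibitem[BSa]{BSa} P.~Biane and R.~Speicher. Stochastic calculus with respect to free Brownian motion and analysis on Wigner space. \emph{Probability Theory and Related Fields}, 112:373--409, 1998.

\bibitem[BSb]{BSb} P.~Biane and R.~Speicher. Free diffusions, free entropy and free Fisher information. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 37:581--606, 2001.

\bibitem[B]{B} J.-M.~Bismut. Martingales, the Malliavin calculus and hypoellipticity under general H\"ormander's conditions. \emph{Z. Wahrsch. Verw. Gebiete}, 56:469--505, 1981.

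\bibitem[CD-M]{CD} M.~Capitaine and C.~Donati-Martin. The L\'evy area process for the free Brownian motion. \emph{Journal of Functional Analysis}, 179:153--169, 2001.

\bibitem[CS]{CS} A.~Connes and D.~Shlyakhtenko. $L^2$-homology for von Neumann algebras. \emph{J. Reine Angew. Math.}, 586:125--168, 2005.

\bibitem[Da]{Da} Y.~Dabrowski. A note about proving non-$\Gamma$ under a finite non-microstates free Fisher information assumption. \emph{Journal of Functional Analysis}, 258:3662--3674, 2010.

\bibitem[Db]{Db} Y.~Dabrowski. A non-commutative path space approach to stationary free stochastic differential equations. arXiv:1006.4351.

\bibitem[Dc]{Dc} Y.~Dabrowski. Time reversal of free diffusions I. arXiv:1402.4774.

\bibitem[DS]{DS} A.~Deya and R.~Schott. On the rough-paths approach to non-commutative stochastic calculus. \emph{Journal of Functional Analysis}, 265:594--628, 2013.

\bibitem[Di]{Di} C.-P.~Diez. Sobolev--Wigner spaces. arXiv:2303.13487.

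\bibitem[FP]{FP} D.~Feyel and A.~de La Pradelle. Curvilinear integrals along enriched paths. \emph{Electronic Journal of Probability}, 11:860--892, 2006.

\bibitem[G]{G} M.~Gubinelli. Controlling rough paths. \emph{Journal of Functional Analysis}, 216:86--140, 2004.

\bibitem[H]{H} L.~H\"ormander. Hypoelliptic second order differential equations. \emph{Acta Mathematica}, 119:147--171, 1967.

\bibitem[J]{J} D.~Jekel. On counterexamples to the unification of free entropy. arXiv:2610.27243.

\bibitem[K]{K} V.~Kargin. On free stochastic differential equations. \emph{Journal of Theoretical Probability}, 24:821--848, 2011. arXiv:1101.2697.

\bibitem[L]{L} T.~Lyons. Differential equations driven by rough signals. \emph{Revista Matem\'atica Iberoamericana}, 14:215--310, 1998.

\bibitem[MSW]{MSW} T.~Mai, R.~Speicher, and M.~Weber. Absence of algebraic relations and of zero divisors under the assumption of full non-microstates free entropy dimension. \emph{Advances in Mathematics}, 304:1080--1107, 2017.

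\bibitem[MSY]{MSY} T.~Mai, R.~Speicher, and S.~Yin. The free field: zero divisors, Atiyah property and realizations via unbounded operators. arXiv:1805.04150.

\bibitem[M]{M} P.~Malliavin. Stochastic calculus of variation and hypoelliptic operators. In \emph{Proceedings of the International Symposium on Stochastic Differential Equations (Kyoto, 1976)}, pages 195--263. Wiley, 1978.

\bibitem[MS]{MS} J.~A.~Mingo and R.~Speicher. \emph{Free Probability and Random Matrices}. Springer, 2017.

\bibitem[ST]{ST} D.~Shlyakhtenko and T.~Tao. Fractional free convolution powers. With an appendix by D.~Jekel. \emph{Indiana University Mathematics Journal}, 71, 2022.

\bibitem[Va]{Va} D.~Voiculescu. The analogues of entropy and of Fisher's information measure in free probability theory, II. \emph{Inventiones Mathematicae}, 118:411--440, 1994.

\bibitem[Vb]{Vb} D.~Voiculescu. The analogues of entropy and of Fisher's information measure in free probability theory, V. \emph{Inventiones Mathematicae}, 132:189--227, 1998.

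\bibitem[WY]{WY} J.~Wei and Z.~Yin. Well-posedness and stationary distribution of free stochastic differential equations. arXiv:2606.31528.

\end{thebibliography}
\end{document}
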